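\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title[Quasisymmetric double suspensions]{A solution to the Siebenmann--Sullivan problem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{double suspension, homology sphere, quasisymmetric map, wild quasicircle}

\begin{abstract}
The double suspension of a non-simply connected homology sphere is homeomorphic to a sphere, but never by a bi-Lipschitz map. In 1979, Siebenmann and Sullivan asked whether the homeomorphism can be quasisymmetric. We show that it can. For every $n\geq 20$ we exhibit a homology $(n-2)$-sphere with infinite fundamental group whose double suspension is quasisymmetrically equivalent to the round $n$-sphere.
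\end{abstract}
\maketitle

\section{Introduction}

A homeomorphism $H$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\leq s\,d(x,z)$ implies $d(Hx,Hy)\leq\eta(s)\,d(Hx,Hz)$. An \emph{Edwards sphere} is the double suspension, with a polyhedral metric, of a closed manifold which has the homology of a sphere but is not simply connected. By the theorem of Cannon and Edwards \cite{Ca,Ed}, an Edwards sphere is homeomorphic to a sphere.

Siebenmann and Sullivan \cite{SS} showed that no such homeomorphism is bi-Lipschitz, because the image of the suspension circle in $S^n$ must have Hausdorff dimension at least $n-2$. Quasisymmetric maps can raise dimension, so their work left the following question.

\begin{question}\label{q}
Can an Edwards sphere be quasisymmetrically equivalent to the round sphere?
\end{question}

The problem reappears in the list of Heinonen and Semmes \cite{HS}. Negative answers were found for related spaces: by Semmes \cite{Se} for the Bing double, by Heinonen and Wu \cite{HW} for products of the Whitehead space with Euclidean spaces, and by Pankka and Wu \cite{PW} for a larger class of decomposition spaces. To our knowledge, Question \ref{q} has not been decided for any Edwards sphere. We prove:

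\begin{theorem}\label{main}
For every $n\geq20$ there is a closed smooth $(n-2)$-manifold $\Sigma$, with the integral homology of $S^{n-2}$ and with infinite fundamental group, whose double suspension is quasisymmetrically equivalent to $S^n$.
\end{theorem}

Restricting the equivalence to the suspension circle gives:

\begin{corollary}
For every $n\geq20$ there is a quasisymmetrically embedded circle in $S^n$ whose complement is homeomorphic to $\Sigma\times\R^2$. In particular, this circle is wild.
\end{corollary}

We do not treat $5\leq n<20$, and the double suspension of the Poincar\'e sphere remains undecided.

The Cannon--Edwards theorem also lies behind Guilbault's counterexamples to de Groot's absolute cone conjecture \cite{Gu}. Local homology cannot distinguish the link $\Sigma$ from a sphere, and the one remaining difference, its fundamental group, does not prevent $\cone(\Sigma)\times\R$ from being Euclidean away from its boundary. At every scale of our construction, we alter Euclidean space in a way that local homology does not detect, kill the resulting local fundamental groups with one long chain whose cross-section is bounded by $\Sigma$, and recognize the result as Euclidean space again. The links of the chain can be made arbitrarily small without becoming more complicated. This allows the process to be repeated with uniform bounds.

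Several other ideas are borrowed. Replacing disks by acyclic objects goes back to Cannon's gropes \cite{Ca}, our contractible manifolds are Newman's \cite{Ne}, and the use of compactness to make topological constructions uniform follows Sullivan \cite{Su} and Tukia--V\"ais\"al\"a \cite{TV}. The distortion which builds up from one scale to the next is removed by Nash's twisting \cite{Na}.

\section{Definitions, notation, and terminology}

Throughout, $n\geq20$, $m=n-1$, $k=n-8$ and $S^1=\R/\Z$. Homology has integer coefficients. Corners are rounded without comment.

\subsection{Double suspensions}
Give $\cone(\Sigma)=\Sigma\times[0,1]/\Sigma\times\{0\}$ the metric $ds^2+s^2g_\Sigma$. The double suspension of $\Sigma$ is
\[
X=(\cone(\Sigma)\times S^1)\cup(\Sigma\times D^2),
\]
with the induced length metric. This is bi-Lipschitz equivalent to the polyhedral metric coming from any smooth triangulation of $\Sigma$. Since $X$ is connected and doubling, a homeomorphism $H:X\to S^n$ is quasisymmetric provided that, for some constant $A$ and all $z$ and $\delta$,
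\begin{equation}\tag{\dag}
\sup_{d(z,z')\leq\delta}d(Hz,Hz')\leq A\inf_{d(z,z')\geq\delta}d(Hz,Hz');
\end{equation}
see \cite[Th.\ 10.19]{He}.

\subsection{Uniform families}\label{unif}
Many objects will depend on a small number $r>0$ with $1/r\in\Z$. Constants implied by $O(\cdot)$ never depend on $r$. A family of Riemannian manifolds, submanifolds or smooth maps is \emph{uniform} if it has bounded geometry after all distances are multiplied by $1/r$. That is, curvatures and derivatives of each order are bounded, while injectivity radii and the widths of collars and tubular neighborhoods are bounded below.

A uniform compact connected manifold of dimension at least $3$ contains a uniformly embedded curve passing within $O(r)$ of every point. To find one, walk around a spanning tree of an $r$-net. The resulting curve visits each $r$-ball a bounded number of times. Cut it into arcs of length about $r$ and perturb these in a bounded number of rounds. Each arc has boundedly many others to avoid, so a volume count shows that it can avoid them by a fixed multiple of $r$. In the same way the curve can be made to avoid, or to begin on, a given uniform submanifold of codimension at least $3$.

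Let $p:Z\to\R^m\times S^1$ be a family of proper maps of $n$-manifolds with $O(r)$-dense images. We call it \emph{locally acyclic} (\emph{locally $1$-connected}) if for each $R$ there is an $R'$ such that, for small $r$, all inclusions
\[
p^{-1}B(x,Rr)\subseteq p^{-1}B(x,R'r)
\]
are trivial on reduced homology (on fundamental groups). If both conditions hold, then $p$ is an $O(r)$-homotopy equivalence, by the eventual Hurewicz theorem \cite[\S5]{Qu}.

A polyhedral pair mapped to $\R^m\times S^1$ is \emph{$r$-acyclic} if, for a fine triangulation, its relative chain complex has a contraction moving simplices by $O(r)$. In that case one member of the pair is locally acyclic if and only if the other is. If an oriented cobordism is $r$-acyclic relative to one end, then it is $r$-acyclic relative to the other, by dualizing the contraction.

\subsection{Tools from the topology of manifolds}
For a unit cube $\sigma\subseteq\R^n$, let $\sigma^s$ be its closed $s$-neighborhood in the sup norm.

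\begin{enumerate}
\item[(T1)] \emph{The $\alpha$-approximation theorem, in local form} \cite{CF}. For each small $\delta>0$ there is $\varepsilon>0$ with this property. If a proper map $p$ from an $n$-manifold $Z$ is an $\varepsilon$-homotopy equivalence over $\sigma^3$, then there is an embedding $g:\sigma^2\to Z$ whose image contains $p^{-1}(\sigma^{7/4})$, with $pg$ within $\delta$ of the inclusion.

\item[(T2)] \emph{Deformation of embeddings} \cite{EK}. Let $U$ be an open neighborhood of a compact set $A$ in a manifold. Every embedding of $U$ close to the inclusion agrees on $A$ with a homeomorphism supported in $U$. This homeomorphism depends continuously on the embedding and is the identity for the inclusion. If the embeddings are the identity on a fixed neighborhood of a closed set, the homeomorphisms may be taken to be the identity near that set.

\item[(T3)] \emph{Smoothing} \cite{KS}. Let $e:U\to U'$ be a topological embedding of smooth $n$-manifolds which is a smooth embedding near a closed set $D$. Suppose that $H^i(U,D;\pi_i(Top/O))=0$ for all $i$. Given a compact $A\subseteq U$, there is a compactly supported homeomorphism $a$ of $U$, the identity near $D$, such that $ea$ is a smooth embedding near $A$. Recall that $Top/O$ is $2$-connected.

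\item[(T4)] \emph{Borel rigidity} \cite{BL}. Let $\pi$ be a torsion-free hyperbolic group. A homotopy equivalence of compact aspherical $n$-manifolds with fundamental group $\pi\times\Z$, which is a homeomorphism on the boundary, is homotopic rel boundary to a homeomorphism. (By \cite{BL}, $\pi\times\Z$ satisfies the Farrell--Jones conjectures, so the relative structure set is trivial.)

\item[(T5)] \emph{Lipschitz approximation} \cite{Su,TV}. A homeomorphism of compact smooth $n$-manifolds which is a diffeomorphism on the boundary may be replaced by a bi-Lipschitz homeomorphism with the same boundary values.
\end{enumerate}

\subsection{The homology spheres}\label{model}
For a large integer $l$, let $K$ be the $2$-complex of the presentation
\[
\pi=\Big\langle \alpha,\beta\ \Big|\ \alpha\prod_{i=1}^{l}[\alpha^i,\beta^i],\ \ \beta\prod_{i=l+1}^{2l}[\alpha^i,\beta^i]\Big\rangle .
\]
The relators have length at least $l^2$ and are not proper powers, while pieces have length $O(l)$. So the presentation is $C'(1/6)$. Hence $K$ is aspherical and $\pi$ is an infinite torsion-free hyperbolic group \cite{LS}. The exponent sums show that $K$ is acyclic. The quotient of $\pi$ by $\alpha$ is cyclic and perfect, so $\alpha$ normally generates $\pi$.

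Let $T\subseteq\R^5$ be a smooth regular neighborhood of $K$, and let $\alpha$ also denote a smooth loop in $T$ representing $\alpha$. Put
\[
N=T\times D^{m-5},\qquad \Sigma=\partial N .
\]
Then $\Sigma$ is a homology $(n-2)$-sphere, and $\Sigma\hookrightarrow N$ is $(n-4)$-connected. In particular, $\pi_1(\Sigma)=\pi$.

\begin{lemma}\label{C}
There is a compact contractible smooth domain $C\subseteq\R^m$ with $\partial C=\Sigma$ and $C\cup_\Sigma N\approx S^m$. Its interior contains a smooth $(m-2)$-sphere $F$ with a tubular neighborhood $F\times D^2$, and a smooth $7$-disk $S$, such that
\begin{enumerate}
\item $S\cap(F\times D^2)=\Delta\times D^2$ for a $5$-disk $\Delta\subseteq F$,
\item $S-F\hookrightarrow C-F$ is $(n-10)$-connected, and
\item there is a smooth $\varphi:C-F\to T$ which equals $\alpha(\arg v)$ at points $(z,v)\in F\times D^2$, and whose restriction to $\Sigma$ is homotopic to the projection.
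\end{enumerate}
\end{lemma}

\begin{proof}
Attach a $2$-handle $\Delta\times D^2$, with cocore $\Delta$, to $E_0=T\times S^1\times[0,1]$ along a curve representing $(\alpha,1)\in\pi\times\Z$. The result $B$ is acyclic. In $\pi_1(B)$ the element $\alpha$ is central and normally generates, so the image of $\pi$ is cyclic and perfect. Thus $B$ is contractible. It has a $3$-dimensional spine, so $\partial B$ is simply connected and $B$ is a $7$-disk. Homotope the projection $E_0\to T$ to equal $\alpha(\arg v)$ on the attaching region.

Now let $S^m=\partial(B\times D^{n-7})$, $F=\partial(\Delta\times D^{n-7})$, and $S=B\times\{pt\}$ with $pt\in\partial D^{n-7}$. The exterior of $F$ is
\[
E=(E_0\times\partial D^{n-7})\cup((E_0\cap\partial B)\times D^{n-7}).
\]
The projection $E\to E_0$ is $(n-8)$-connected, and $E_0\times\{pt\}$ is a section of it. Composing it with $E_0\to T$ and extending radially over the tube defines $\varphi$ on $S^m-F$.

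By general position, embed $T$ in $\inte E-S$ in the homotopy class of $T\subseteq E_0$. Its normal bundle is stably trivial, hence trivial, so the embedding extends to $N$. Put $C=S^m-\inte N$. This is acyclic by duality and simply connected by general position. Removing $N$ does not affect connectivity in the range of (2). Finally, stereographic projection from a point of $\inte N$ places $C$ in $\R^m$.
\end{proof}

The next lemma supplies an acyclic substitute for $D^2\times\R$ over which the loop $\alpha$ extends. Let $T_k\subseteq\R^k$ be a regular neighborhood of $T\times D^{k-5}$, so that $N\subseteq\inte T_k\times D^7$.

\begin{lemma}\label{Y}
There are a compact $3$-manifold $Y_0$ and smooth maps $q:Y_0\to D^2\times S^1$ and $\psi:Y_0\to T$ such that
\begin{enumerate}
\item $q$ identifies collars of the two boundaries, and $\psi=\alpha(\arg v)$ on that collar,
\item the infinite cyclic cover $Y$ of $Y_0$ induced by $q$ is acyclic, and
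\item there is an embedding $j_0:Y_0\times D^k\to D^2\times S^1\times\inte T_k$, close to $(q,\psi)$, which near $\partial Y_0\times D^k$ is $(y,u)\mapsto(y,\psi(y)+\varepsilon u)$ for a small $\varepsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of a $4$-dimensional thickening of $K$ is a homology $3$-sphere with a $\pi_1$-surjective map to $T$. In it, choose a knot $J$ mapping to $\alpha$. Twisting the bands of a Seifert surface and passing them through one another changes $J$ by a homotopy, and adds an arbitrary symmetric matrix to the Seifert matrix. So we may assume that $J$ has Alexander polynomial $1$. Let $Y_0$ be its exterior. Identify the longitude with $\partial D^2$ and the meridian with $S^1$, and extend this identification to a degree one map $q$. This gives (1) and (2).

Perturb $(q,\psi)$, away from the collar, to an embedding. Over the collar it is a graph, which frames its normal bundle there. The only obstruction to extending this framing is a relative $w_2$, evaluated on a Seifert surface of genus $g$. Since the target is parallelized, this equals the relative $w_2$ of $TY_0$ with respect to the framing from $D^2\times S^1$, which is $-2g\equiv0$. So the framing extends, giving (3).
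\end{proof}

\section{Uniform homeomorphisms}

The two lemmas of this section add uniformity to (T1) and (T3).

\begin{lemma}\label{patch}
Let $p:Z\to\R^m\times S^1$ be a uniform family of proper $O(r)$-homotopy equivalences of $n$-manifolds, for which preimages of $r$-balls have diameter $O(r)$. Then, for arbitrarily small $r$, there are homeomorphisms $h:Z\to\R^m\times S^1$ within $O(r)$ of $p$ such that the maps $h$ and $h^{-1}$ are equicontinuous after distances are multiplied by $1/r$.
\end{lemma}

\begin{proof}
Let $L$ be a large integer, take $1/r$ to be a large multiple of $5L$, and multiply distances by $1/(Lr)$. The target is then tiled by unit cubes, and $p$ is an $O(1/L)$-equivalence. Given $\delta>0$, fix $L$ so large that (T1) provides embeddings $g_\sigma:\sigma^2\to Z$ with $pg_\sigma$ within $\delta$ of the inclusion.

By Cheeger--Gromov compactness, finitely many of the pieces $p^{-1}(\sigma^3)$ suffice to approximate all the others, by $2$-bi-Lipschitz maps which nearly commute with $p$. Choose $g_\sigma$ for these pieces and transport the choice to the others. Then the $g_\sigma$ and their inverses are equicontinuous.

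Color the cubes by their coordinates mod $5$. Let $A_i$ be the union of the cubes of the first $i$ colors, and fix $1>s_1>s_2>\dots>1/2$. Suppose we have an embedding $g_i$ of the $s_i$-neighborhood of $A_i$ with $pg_i$ close to the inclusion. Let $\sigma$ have the next color. Then $g_\sigma^{-1}g_i$ is close to the inclusion on the part of its domain in $\sigma^{3/2}$. By (T2), it agrees on the part of $\sigma^1$ within $s_{i+1}$ of $A_i$ with a small homeomorphism $u_\sigma$ of $\sigma^2$. Define $g_{i+1}$ to be $g_i$ within $s_{i+1}$ of $A_i$, and $g_\sigma u_\sigma$ on $\sigma^{s_{i+1}}$. Two points with the same image are close together, and hence lie in the domain of one of these embeddings. So $g_{i+1}$ is an embedding.

There are $5^n$ rounds and finitely many shapes of overlap, so a value of $\delta$ depending only on $n$ suffices. The continuity in (T2) shows that the $u_\sigma$ lie in a compact set of homeomorphisms in each round. Thus equicontinuity persists. The last $g_i$ is a proper open embedding, hence a homeomorphism. Let $h$ be its inverse.
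\end{proof}

Let $C^+$ be $C$ with an external collar attached.

\begin{lemma}\label{smooth}
Let $\iota_0:C^+\times\R/b\Z\to\R^m\times S^1$ be a family of topological embeddings, where the integer $b$ depends on $r$. Suppose that their restrictions to the sets $C^+\times[i-1,i+1]$, $i\in\Z$, lie in one compact set of embeddings after translation by suitable vectors of $r\Z^n$ and magnification by $1/r$. Then there are homeomorphisms $a$ of $C^+\times\R/b\Z$, the identity near the boundary, such that $\iota=\iota_0a$ is a smooth embedding on $C\times\R/b\Z$ and, for some $c$ independent of $r$,
\begin{equation}\label{bounds}
|d\iota|\leq cr,\qquad |(d\iota)^{-1}|\leq c/r,\qquad |d^2\iota|\leq cr .
\end{equation}
\end{lemma}

\begin{proof}
Choose an intermediate copy $C^1$, with $C\subseteq\inte C^1$ and $C^1\subseteq\inte C^+$. For each $e$ in the compact set, (T3) gives a homeomorphism $a$ supported in $\inte C^+\times(-\frac12,\frac12)$ such that $ea$ is smooth near $C^1\times[-\frac13,\frac13]$. For $e'$ near $e$, (T2) gives $a'$, depending continuously on $e'$, with $e'a'=ea$ there. Pass to a finite subcover and make these changes at every integer. The compactness hypothesis still holds, and now only finitely many normalized embeddings occur on the sets $C^1\times[i-\frac13,i+\frac13]$.

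Repeat the argument in $\inte C^1\times(i,i+1)$, relative to the two ends. Only finitely many pairs of ends occur, since we normalize by lattice translations. The relative cohomology is concentrated in degree $1$, so (T3) applies. Afterwards only finitely many normalized smooth embeddings occur on the sets $C\times[i,i+1]$, and \eqref{bounds} follows.
\end{proof}

\section{Chains with small links}

The following proposition is the main construction. The point is that $c$ does not depend on $r$.

\begin{proposition}\label{chain}
There is a constant $c$ such that, for arbitrarily small $r$, there are an integer $b\geq2$ and a smooth embedding $\iota:C\times\R/b\Z\to\inte C\times S^1$ for which
\begin{enumerate}
\item the image lies within $cr$ of $(F\cup S)\times S^1$,
\item the bounds \eqref{bounds} hold, and
\item there is a bi-Lipschitz homeomorphism $w$ from $\Sigma\times[0,1]\times S^1$ onto the closure of the complement of the image in $C\times S^1$, with
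\[
w(x,0,t)=(x,t),\qquad w(x,1,t)=\iota(x,bt).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We build manifolds $V_1$, $V_2$ and $Z$, each with a map $p$ to $\R^m\times S^1$ which is the identity outside an $O(r)$-neighborhood of $(F\cup S)\times S^1$. Write $V_i^C$ for $p^{-1}(C\times S^1)$, and $D^2_r$ for the disk of radius $r$. The fixed compact manifolds $Y_0$, $T_k$, $D^k$ and $C$ are scaled by $r$ whenever they occur as factors. Every gluing map will be uniform, so all three manifolds and their maps $p$ are uniform, and preimages of $r$-balls have diameter $O(r)$.

\medskip\noindent\emph{The manifold $V_1$.}
Let $Y_r$ be the $(1/r)$-fold cyclic cover of $Y_0$. Lifting and scaling $q$ gives a map $Y_r\to D^2_r\times S^1$ of period $r$. Obtain $V_1$ from $\R^m\times S^1$ by replacing $F\times D^2_r\times S^1$ with $F\times Y_r$, and use this map to define $p$. The maps $\varphi$ and $\psi$ fit together to a map $V_1^C\to T$, still called $\varphi$.

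By Lemma \ref{Y}(2), the mapping cone of $Y\to D^2\times\R$ is a contractible finite free $\Z[\Z]$-complex. It therefore has a contraction which moves cells by a bounded number of periods. Hence $V_1$ is locally acyclic.

\medskip\noindent\emph{The manifold $V_2$.}
By \S\ref{unif}, there is a uniform arc in $F$ which begins on $\partial\Delta$, otherwise avoids $\Delta$, and is $O(r)$-dense in $F$. Thicken it to a $5$-dimensional band, and let $\Delta_r$ be the union of the band with $\Delta$. Put
\[
S_r=S\cup(\Delta_r\times D^2_{2r}),\qquad \Lambda=S_r\times S^1,\qquad P=p^{-1}(\Lambda)\subseteq V_1 .
\]
Thus $S_r$ is a $7$-disk with a long finger, and $P$ is an $8$-manifold obtained from $\Lambda$ by replacing $\Delta_r\times D^2_r\times S^1$ with $\Delta_r\times Y_r$. Choose a uniform tubular neighborhood $\nu=P\times D^k$ of $P$ in $V_1$. Along $\Delta_r\times Y_r$, take it from a tubular neighborhood of $\Delta_r$ in $F$.

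Let $\Lambda^+$ be $\Lambda$ with a collar of width comparable to $r$, and let
\[
G=\Lambda^+\times T_k .
\]
Define an embedding $j:\nu\to\inte G$ as follows. On $\Delta_r\times Y_r\times D^k$ it is the product of the identity of $\Delta_r$ with the scaled lift of $j_0$. Elsewhere it is $(y,u)\mapsto(y,\varphi(y)+\varepsilon u)$. Let $G\cup G'$ be the double of $G$, and put
\[
V_2=(V_1-\inte\nu)\cup_{\partial\nu}\big((G\cup G')-\inte j(\nu)\big).
\]
On the second piece, let $p$ be the projection to $\Lambda^+$. The two definitions of $p$ differ by $O(r)$ along $\partial\nu$, and we interpolate in a collar.

\medskip\noindent\textsc{Claim 1.} \emph{There is a homeomorphism $\zeta:N\times S^1\to V_2^C$ which is the identity on $\Sigma\times S^1$ and is homotopic to the evident map into $G'\simeq T\times S^1$.}

\smallskip
Compare the decompositions of $P$ and $V_1^C$ along the boundary of the tube of radius $r$. Outside the tube, the inclusion is $(n-10)$-connected by Lemma \ref{C}(2). On the tube and on its boundary it is $(n-4)$-connected, since $\Delta_r$ is a disk and $F$ is an $(n-3)$-sphere. So $P\hookrightarrow V_1^C$ is $(n-10)$-connected, and hence so is
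\[
G\hookrightarrow V_1^C\cup_\nu G .
\]
There is a map $V_2^C\to V_1^C\cup_\nu G$ which folds $G'$ onto $G$. It is $(n-9)$-connected, because $(\nu,\partial\nu)$ is $(k-1)$-connected and $G$ has a $3$-dimensional spine. It follows that $G'\hookrightarrow V_2^C$ is $(n-10)$-connected.

Use $\varphi$ on $V_1^C$, the projection $T_k\to T$ on $G\cup G'$, and the last coordinate of $p$, to define
\[
\theta:V_2^C\to T\times S^1\subseteq N\times S^1 .
\]
These maps agree along $\partial\nu$ up to a small homotopy, by the choice of $j$. By Lemma \ref{C}(3), we may homotope $\theta$ to be the identity on the boundary. Its restriction to $G'$ is a homotopy equivalence.

So $\theta$ is an isomorphism on $\pi_i$ for $i\leq n-10$. In particular, $V_2^C$ has fundamental group $\Gamma=\pi\times\Z$, and its universal cover has no reduced homology in degrees $\leq n-10$. Also $(V_2^C,\partial V_2^C)$ is $(n-10)$-connected. For $i\geq n-9$ we have $n-i\leq9\leq n-10$, so
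\[
H_i(V_2^C;\Z\Gamma)\cong H^{n-i}(V_2^C,\partial V_2^C;\Z\Gamma)=0 .
\]
Thus $V_2^C$ is aspherical and $\theta$ is a homotopy equivalence. The claim follows from (T4).

\medskip\noindent\emph{The manifold $Z$.}
By \S\ref{unif}, choose a uniform closed curve $\gamma:\R/b\Z\to\inte\Lambda^+$, with speed comparable to $r$, which is $O(r)$-dense in the intrinsic metric of $\Lambda^+$. By including one trip around a circle $\{pt\}\times S^1$, arrange that it has degree one over $S^1$. A uniform normal framing of $\gamma$ gives a tube $D^7\times\R/b\Z$ in $\Lambda^+$. Since $N\subseteq\inte T_k\times D^7$, we obtain a uniform embedding
\[
e:N\times\R/b\Z\to\inte G' .
\]
Let $W$ be the closure of the complement of its image in $V_2^C$.

\medskip\noindent\textsc{Claim 2.} \emph{For a suitable uniform framing of $\gamma$, there is a homeomorphism $\Sigma\times[0,1]\times S^1\to W$ taking $(x,0,t)$ to $(x,t)$ and $(x,1,t)$ to $e(x,bt)$.}

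\smallskip
Identify $\R/b\Z$ with $S^1$ by scaling. Shrink $N$ along a collar and apply $\zeta$. This gives an embedding $e_0$ of $N\times S^1$ for which the claim holds. By (T3), we may assume that $e_0$ is smooth. The embeddings $e_0$ and $e$ are homotopic, so by general position an ambient isotopy makes them agree on the $6$-manifold $T\times S^1$. By uniqueness of tubular neighborhoods they then differ, up to isotopy, by a map $T\times S^1\to O(m-5)$.

Since $T$ is acyclic, the homotopy class of this map is determined by its restriction to $\{pt\}\times S^1$. We can make it trivial by reflecting the framing of $\gamma$, or adding one full twist, or both. These changes preserve uniformity, and the claim follows.

\medskip
Now remove the interior of the image of $e$ from $V_2$, and glue in $C\times\R/b\Z$ along $e|_{\Sigma\times\R/b\Z}$. Call the result $Z$, and call the inserted piece the \emph{chain}. Extend $p$ over the chain so that $C\times\{t\}$ is mapped within $O(r)$ of $\gamma(t)$.

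\medskip\noindent\textsc{Claim 3.} \emph{The map $p:Z\to\R^m\times S^1$ is an $O(r)$-homotopy equivalence.}

\smallskip
We first consider homology. The pair $(G,j(P))$ is $r$-acyclic, because $T_k$ is acyclic and $P\to\Lambda$ has the bounded contraction described for $V_1$. Gluing $G\times[0,1]$ to $V_1\times[0,1]$ along $\nu$ gives a cobordism from $V_1$ to $V_2$ which is $r$-acyclic relative to $V_1$. By duality it is $r$-acyclic relative to $V_2$. Next, $N\cup_\Sigma C$ bounds a disk $D^{m+1}$. Gluing $D^{m+1}\times\R/b\Z$ to $V_2\times[0,1]$ along $e$ gives a cobordism from $V_2$ to $Z$. It is $r$-acyclic relative to both ends, since $N$ and $C$ are acyclic. Hence $Z$ is locally acyclic.

Now take a loop in $Z$ lying over a ball of radius $Rr$. All the homotopies that follow stay within $O(r)$ of that ball. Since $C$ is simply connected, the loop can be pushed off the interior of the chain. It suffices to write it as a product of conjugates of loops in the sets $e(\Sigma\times\{t\})$, for these die in $C\times\{t\}$. By general position we may do this in $V_2$, and indeed in $V_1\cup_\nu G$, identifying $G'$ with $G$.

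Call a loop in some $\{z\}\times T_k$ a \emph{fiber loop}. A path in $G$ with ends in $P$ is, up to fiber loops, homotopic to a path in $P$, because its projection to $\Lambda^+$ can be followed in $P$ to within $O(r)$. So only fiber loops and loops in $V_1$ need be considered. Away from $F\times S^1$, the latter contract. Near $F\times S^1$, the density of $\Delta_r$ lets us slide them into $\{z\}\times Y_r$ with $z\in\Delta_r$, and hence into $G$. There they are homotopic to fiber loops, since their projections contract in $\{z\}\times D^2_r\times S^1$. Finally, the density of $\gamma$ lets us slide any fiber loop into some $e(N\times\{t\})$, and from there into $e(\Sigma\times\{t\})$. Thus $Z$ is locally $1$-connected, and the claim follows from \S\ref{unif}.

\medskip
Lemma \ref{patch} now gives a homeomorphism $h:Z\to\R^m\times S^1$. On a fixed neighborhood of $\Sigma\times S^1$, far from the chain, $h$ is within $O(r)$ of the identity. For small $r$ we can use (T2) to make it the identity on $\Sigma\times S^1$ without changing it near the chain.

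The restriction of $h$ to the chain, together with a uniform collar, satisfies the hypothesis of Lemma \ref{smooth}. That lemma changes it, by an ambient homeomorphism supported in the image of the collared chain, to a smooth embedding $\iota$ satisfying (1) and (2). Claim 2 gives a homeomorphism $w$ with the boundary values required in (3), and (T5) makes it bi-Lipschitz.
\end{proof}

\section{Removing distortion}

If we simply iterated $\iota$, its distortion would be multiplied at each step. But the next chain lies very close to $(F\cup S)\times S^1$, which has codimension two, and along that set the distortion can be reset.

The \emph{distortion} of an injective linear map is the ratio of its largest to its smallest singular value. The distortion of a $C^1$ map at a point is that of its differential.

\begin{lemma}\label{nash}
For each $\kappa>1$ there is a $\kappa'$ with the following property. Let $f$ be a $C^1$ embedding of an open set $U\subseteq\R^n$ in $\R^n$, with distortion less than $\kappa$ on a closed subset $A_0$ of $U$. Let $A$ be a compact subset of a smooth submanifold $A^+\subseteq U$ of codimension at least $2$. Then there is a smooth diffeomorphism $h$ of $U$, with compact support in $U-A_0$, such that $fh$ has distortion less than $\kappa'$ on $A$.
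\end{lemma}

\begin{proof}
Let $U_1\supseteq A_0$ be the open set on which the distortion is less than $\kappa$. Choose smooth functions $\chi_1,\chi_2:A^+\to[0,1]$, with compact supports missing $A_0$, such that $\chi_2=1$ near $A-U_1$ and $\chi_1=1$ near the support of $\chi_2$. We may assume that $f$ is smooth near these supports. Indeed, a $C^1$-small $C^1$ diffeomorphism supported in $U-A_0$ arranges this, and at the end the total diffeomorphism can be approximated by a smooth one.

Let $g$ be the Euclidean metric on $A^+$, let $g_f$ be the metric induced by $f$, and let $\lambda$ be large. Following Nash \cite{Na}, write $\lambda^2\chi_2^2g$ as a finite sum of terms $a^2d\xi^2$, with each $a$ supported in a ball. For each term in turn, replace the current embedding of $A^+$ by
\[
f+\frac a\mu\big(\nu_1\cos\mu\xi+\nu_2\sin\mu\xi\big),
\]
where $\nu_1,\nu_2$ are orthonormal normal fields over the ball. This adds $a^2d\xi^2+O(1/\mu)$ to the induced metric. For large $\mu$ the new map is a section of a tubular neighborhood of the old one, so it is an isotopic embedding. We reach an embedding whose induced metric is within a factor $2$ of $g_f+\lambda^2\chi_2^2g$. At a point of $A$, either $g_f$ is within a factor $\kappa^2$ of a multiple of $g$, or $\chi_2=1$. So for large $\lambda$ the new embedding has distortion at most $2\kappa$ on $TA^+|_A$. Realize this change by an ambient isotopy whose support misses $A_0$ and meets $A^+$ only where $\chi_1=1$.

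It remains to adjust the normal directions. At a point of $A^+$, let $L_1$ and $L_2$ be the restrictions of the differential to $TA^+$ and to its orthogonal complement. Deform $L_2$ by linearly removing its component in the image of $L_1$, and linearly moving the positive factor of the remaining component to $|L_1|$ times the identity. Run this deformation for time $\chi_1$. By uniqueness of tubular neighborhoods, it is realized by a diffeomorphism fixing $A^+$ and supported in $U-A_0$.

Where $\chi_1=1$, the resulting differential has the same distortion as $L_1$. At the other points of $A$ we began with distortion less than $\kappa$, and by compactness the deformation keeps it below a bound depending only on $\kappa$.
\end{proof}

Let $\ell$ be a positive integer. A smooth embedding $f:C\times\R/\ell\Z\to\R^n$ is \emph{$M$-regular} if
\[
|df_z|\,|df_{z'}^{-1}|\leq M\qquad\text{and}\qquad|d^2f_z|\,|df_z^{-1}|\leq M
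\]
whenever the last coordinates of $z$ and $z'$ differ by at most $1$. This condition is invariant under similarities of $\R^n$.

\begin{proposition}\label{reset}
There is a constant $\kappa$ such that for every $M$ there is an $M'$ with the following property. For each $M$-regular $f$ there is a diffeomorphism $h$ of $C\times\R/\ell\Z$ such that
\begin{enumerate}
\item $h$ is the identity near the boundary, moves the last coordinate by at most $4$, and satisfies $|dh|,|dh^{-1}|\leq M'$, and
\item $fh$ is $M'$-regular, and has distortion less than $\kappa$ on $(F\cup S)\times\R/\ell\Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Up to similarity, the restrictions of $M$-regular maps to the sets $C\times[i-1,i+1]$ form a $C^1$-precompact family. A limit of such maps is an immersion, and it is an embedding on the interior, being a limit of embeddings.

We apply Lemma \ref{nash} in four rounds. In the first, $U=\inte C\times(i-\frac12,i+\frac12)$ and $A=F\times[i-\frac13,i+\frac13]$. In the second, $U=\inte C\times(i,i+1)$ and $A=F\times[i+\frac14,i+\frac34]$. The third and fourth are the same with $S$ in place of $F$. In each round, $A_0$ is the part of $U$ which has already been treated.

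The conclusion of the lemma is a $C^1$-open condition on $f$. So in each round finitely many diffeomorphisms, depending only on $M$, suffice for all $f$ and all $i$. This gives $M'$. The constant $\kappa$ comes from four applications of Lemma \ref{nash}, and does not depend on $M$.
\end{proof}

\section{The parametrization}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
The manifold $C\times D^2$ is contractible and has simply connected boundary, so it is a smooth disk. Hence
\[
S^n=(C\times S^1)\cup(\Sigma\times D^2).
\]
Deleting an interior point of $\Sigma\times D^2$ gives an embedding $f_0:C\times S^1\to\R^n$. All later images lie in that of $f_0$, where the Euclidean and spherical metrics are comparable.

The order of the following choices matters. Take $c$ from Proposition \ref{chain} and $\kappa$ from Proposition \ref{reset}. Choose $M\geq3\kappa c^2$ so large that $f_0$ is $M$-regular. Let $M'$ be given by Proposition \ref{reset}. Last, choose a very small $r$, together with $b$, $\iota$ and $w$ as in Proposition \ref{chain}. We lift $\iota$ and $w$ compatibly to cyclic covers, so that $\iota$ maps $C\times\R/b\ell\Z$ into $C\times\R/\ell\Z$.

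\medskip\noindent\textsc{Claim.} \emph{If $r$ is small enough, and $\Phi$ is $M'$-regular with distortion less than $\kappa$ on $(F\cup S)\times\R/\ell\Z$, then $\Phi\iota$ is $M$-regular.}

\smallskip
Suppose the last coordinates of $z$ and $z'$ differ by at most $1$. Then $\iota(z)$ and $\iota(z')$ lie within $O(r)$ of one point $y$ of $(F\cup S)\times\R/\ell\Z$. At both points $d\Phi$ has the form $d\Phi_y(I+E)$ with $|E|=O(M'^2r)$. For small $r$, the bounds \eqref{bounds} therefore give
\[
|d(\Phi\iota)_z|\,|d(\Phi\iota)_{z'}^{-1}|\leq2\kappa c^2,\qquad
|d^2(\Phi\iota)_z|\,|d(\Phi\iota)_z^{-1}|\leq M'c^3r+2\kappa c^2 .
\]
Both are at most $M$ when $r$ is small. This proves the claim.

\medskip
We also require $M'cr\leq\frac12$. Using the claim and Proposition \ref{reset} alternately, define $M'$-regular embeddings $\Phi_j:C\times\R/b^j\Z\to\R^n$ by
\[
\Phi_0=f_0h_0,\qquad \Phi_{j+1}=\Phi_j\,\iota\,h_{j+1}.
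\]
From here on $r$ is fixed. The symbols $\lesssim$ and $\asymp$ allow constants which depend on $r$, but not on $j$ or on the points involved.

Write points of $\cone(\Sigma)\times S^1$ as $(x,s,t)$. Let $H$ be the identity on $\Sigma\times D^2$. On the \emph{$j$th shell} $b^{-j-1}\leq s\leq b^{-j}$, put
\[
H(x,s,t)=\Phi_j\Big(w\Big(x,\frac{1-b^js}{1-b^{-1}},b^jt\Big)\Big).
\]
These definitions agree where they overlap, by Proposition \ref{chain}(3) and because each $h_j$ is the identity on the boundary. They map the complement of the circle $s=0$ homeomorphically onto the complement of $\bigcap_j\operatorname{im}\Phi_j$.

By periodicity there is an $a_0$ such that the last coordinate of $w(x,u,t)$ is within $a_0$ of $t$, and that of $\iota h_j(x,t)$ is within $a_0$ of $t/b$. Put $a=2a_0$ and
\[
Q_j(t)=\Phi_j\big(C\times[b^jt-a,b^jt+a]\big).
\]
Then $Q_{j+1}(t)\subseteq Q_j(t)$, and $H(x,s,t)\in Q_j(t)$ whenever $0<s\leq b^{-j}$. Fix $x_0\in C$, and let $\rho_j(t)$ be the norm of $d\Phi_j$ at $(x_0,b^jt)$. Regularity gives
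\[
\operatorname{diam}Q_j(t)\lesssim\rho_j(t),\qquad \rho_{j+1}(t)\asymp\rho_j(t),\qquad
\rho_j(t')\asymp\rho_j(t)\ \text{ if }|t-t'|\lesssim b^{-j}.
\]
Also $\sup|d\Phi_{j+1}|\leq\frac12\sup|d\Phi_j|$. So $\bigcap_jQ_j(t)$ is a single point, which we take as the value of $H$ at $s=0$. If $t\neq t'$, then $Q_j(t)$ and $Q_j(t')$ are disjoint for large $j$. By compactness every point of $\bigcap_j\operatorname{im}\Phi_j$ is attained. Thus $H:X\to S^n$ is a homeomorphism.

It remains to verify (\dag). Away from any fixed neighborhood of the circle, $H$ is bi-Lipschitz. So we may assume that $z=(x,s,t)$ with both $s$ and $\delta$ small. Let $B$ be the open ball of radius $\delta$ about $z$. There are three cases.

\medskip\noindent\textbf{Case 1.} $\delta\leq s/2$.

Let $z$ lie in the $j$th shell. Then $B$ lies in that shell and the two adjacent ones. On $B$, the pointwise Lipschitz constant of $H$ is $\lesssim b^j\rho_j(t)$. On $H(B)$, that of $H^{-1}$ is $\lesssim(b^j\rho_j(t))^{-1}$. Applying the first bound to geodesics from $z$ shows that the left side of (\dag) is $\lesssim\delta b^j\rho_j(t)$. Applying the second to a segment from $H(z)$, up to its first exit from $H(B)$, shows that the infimum is $\gtrsim\delta b^j\rho_j(t)$.

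\medskip\noindent\textbf{Case 2.} \emph{$\delta\geq A_1s$, for a large constant $A_1$.}

The image of $\iota$ is a positive distance from $\Sigma\times\R$. So, if $s\leq b^{-j-1}$, regularity of $\Phi_j$ shows that the set
\[
\Phi_j\big(C\times[b^jt-a-1,b^jt+a+1]\big)
\]
contains a ball about $H(z)$ of radius $\gtrsim\rho_j(t)$. If $H(x',s',t')$ lies in this set, then $s'\leq b^{-j}$. It then lies in $Q_j(t')$ as well, so $|t'-t|\leq(2a+1)b^{-j}$. Hence the preimage of the set lies within $A_2b^{-j}$ of $z$, for a constant $A_2$.

Choose $j$ with $A_2b^{-j}<\delta\leq A_2b^{1-j}$. For large $A_1$ we do have $s\leq b^{-j-1}$, so the infimum in (\dag) is $\gtrsim\rho_j(t)$. On the other hand, for some $i$ with $j-i$ bounded, the image of the closure of $B$ is covered by the sets $Q_i(t')$ with $|t'-t|\leq b^{-i}$. Their union has diameter $\lesssim\rho_i(t)\asymp\rho_j(t)$, which bounds the left side.

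\medskip\noindent\textbf{Case 3.} $s/2<\delta<A_1s$.

Let $z$ lie in the $j$th shell. Case 1, with radius $s/2$, shows that the infimum is $\gtrsim\rho_j(t)$. Case 2, with radius $A_1s$, shows that the left side is $\lesssim\rho_j(t)$.

\medskip
So (\dag) holds, and $H$ is quasisymmetric.
\end{proof}

\begin{remark}
The proof applies to every finite, acyclic, aspherical $2$-complex $K$ whose fundamental group is hyperbolic and normally generated by one element. The bound on $n$ is used chiefly in Claim 1 of Proposition \ref{chain}, where connectivity past the middle dimension makes it unnecessary to do any middle-dimensional surgery on $V_2$. A different argument would be needed to reach $n=5$.
\end{remark}

\end{document}
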